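# Higher-dimensional partitions have a limit shape and outgrow MacMahon's formula in every dimension d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p_d(n)$ be the number of $d$-dimensional partitions of $n$. We prove that $c_d=\lim n^{-d/(d+1)}\log p_d(n)$ exists and that a uniformly random partition has a limit shape. We show that $c_d$ is strictly larger than the value predicted by MacMahon's generating function for every $d\ge3$. This was open for $3\le d\le 6$, and in particular for solid partitions. We also prove that $c_d\to e\log 2$.

## 1. Introduction

Put $D=d+1$ and $\mathbb N=\{0,1,\dots\}$. A *$d$-dimensional partition* of $n$ is an ideal (down-set) $I\subset\mathbb N^{D}$ with $n$ elements. Equivalently, it is a weakly decreasing array $\pi:\mathbb N^d\to\mathbb N$ with sum $n$. MacMahon conjectured that $p_d(n)=m_d(n)$, where
$$\sum_n m_d(n)q^n=\prod_{k\ge1}(1-q^k)^{-\binom{k+d-2}{d-1}}.$$
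This is true for $d\le2$ and false for $d\ge3$ [ABMM]. Yeliussizov's descent bijection [Y1], extended to all dimensions in [AY], shows that $m_d(n)$ counts partitions by a statistic other than volume. It is known [BGP] that
$$\log m_d(n)\sim\mu_d\,n^{d/D},\qquad \mu_d=D\,\bigl(\zeta(D)/d^d\bigr)^{1/D}.$$
It was conjectured in [MR] for $d=3$, and in [BGP] for all $d$, that $\log p_d(n)$ has the same asymptotics.

### Previous results

- Bhatia, Prasad and Arora [BPA] proved $\log p_d(n)=\Theta(n^{d/D})$. Convergence of $n^{-d/D}\log p_d(n)$ for $d\ge3$ is stated as open in [Y2] and, in September 2026, in [M].
- Dai, Prymak, Shadrin, Temlyakov and Tikhonov [DPSTT] and Yeliussizov [Y2] proved that the lower limit exceeds $\mu_d$ for $d\ge7$.
- For $3\le d\le6$ the comparison was open. Simulations [DG, M] indicate that the conjecture fails there too. For $d=3$ they give about $1.82$, against $\mu_3\approx1.7898$. The bounds proved in [Y2] are $1.2797$ and $4.0799$.
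- Oganesyan [O] proved $1<n^{-d/D}\log p_d(n)<7200$ for all $d$ and large $n$.
- Limit shapes were known for $d=1$ [V] and $d=2$ [CK].

### New results

Write $|\cdot|$ for Lebesgue measure. Section 2 defines a set $W_d\subset\mathbb R_+^D$ whose complement in the orthant is convex. For a partition $I$, let $K_I$ be its diagram $I+[0,1)^D$, dilated to have volume $|W_d|$.

**Theorem A.** *Let $d\ge2$. Then $0<|W_d|<\infty$, and*
$$c_d:=\lim_{n\to\infty}n^{-d/D}\log p_d(n)\quad\text{exists and equals }D\,|W_d|^{1/D}.$$
*For every $\varepsilon>0$ there is $\delta>0$ such that, for large $n$, a uniformly random partition $I$ of $n$ satisfies*
$$\Pr\bigl(|K_I\,\triangle\, W_d|>\varepsilon\bigr)\le\exp(-\delta n^{d/D}).$$

**Theorem B.** *We have $c_d>\mu_d$ for every $d\ge3$. In the previously open cases:*

| $d$ | 3 | 4 | 5 | 6 |
|---|---|---|---|---|
| $c_d>$ | 1.797 | 1.667 | 1.594 | 1.558 |
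| $\mu_d\approx$ | 1.7898 | 1.6614 | 1.5737 | 1.5088 |

Thus $\log p_d(n)\sim\log m_d(n)$ if and only if $d\le2$. In particular $p_3(n)>m_3(n)$ for all large $n$. Whether this ever happens was asked in [ABMM]; see [DG, §4].

**Theorem C.** *The numbers $r_d=(D!)^{1/D}c_d/D$ are nonincreasing for $d\ge2$, and*
$$c_d=e\log2+O(d^{-1/2}\log^2 d).$$
*Moreover, $c_3<2.2$.*

We do not obtain a closed form for $c_d$ when $d\ge3$.

### Methods and credit

The set $W_d$ comes from Shlosman's maximizing version of the Wulff construction [Sh]. Variational principles for stepped surfaces in bounded domains are known [CKP, S, L], and a continuous antichain model is treated in [EP]. We prove what we need directly, and we control the unbounded parts of a partition with the descent bijection.

The main tool for Theorem B is a new entropy inequality for ideals (Lemma 5). It is in the spirit of Ruozzi's theorem [R] that the Bethe approximation is a lower bound for log-supermodular models, but it also accounts for square faces of the lattice. The proof of Theorem B ends with a finite calculation, given in Section 5.

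## 2. Surface entropy

Coordinates are $x=(x_0,\dots,x_d)$, and $\mathbf 1=(1,\dots,1)$. Distances are in the sup norm, and $F^\varepsilon$ is the $\varepsilon$-neighbourhood of $F$. Until Section 6, constants may depend on $d$.

For bounded $Q\subset\mathbb R^D$, let $\ell(Q)$ be the logarithm of the number of antichains (equivalently, ideals) of the poset $Q\cap\mathbb Z^D$. The function $\ell$ is monotone, subadditive and invariant under lattice translations. It is additive on mutually incomparable sets.

An $a\times b$ grid has $\binom{a+b}{a}$ antichains, so slicing into planes gives $\ell([0,n)^D)\le n^d\log4$. For bounded $F$ put
$$\overline s(F)=\lim_{\varepsilon\downarrow0}\limsup_{L\to\infty}L^{-d}\ell(LF^\varepsilon),$$
and define $\underline s(F)$ in the same way with $\liminf$. Both are invariant under translations and coordinate permutations. Also $\overline s$ is monotone and finitely subadditive, and $\overline s(F)\le(\operatorname{diam}F)^d\log4$.

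Let $\operatorname{pr}(x)=(x_1-x_0,\dots,x_d-x_0)$ and $\Delta=\{v\in\mathbb R_+^D:\sum v_i=1\}$. For $v\in\Delta$ define
$$Q_v(n,\varepsilon)=\{x:\operatorname{pr}(x)\in[0,n)^d,\ |\langle v,x\rangle|\le\varepsilon n\},$$
$$\sigma(v)=\inf_{\varepsilon>0}\limsup_{n\to\infty}n^{-d}\ell(Q_v(n,\varepsilon)).$$
Extend $\sigma=\sigma_d$ to $\mathbb R_+^D$ by homogeneity of degree one, and set
$$W=W_d=\{x\in\mathbb R_+^D:\ \langle v,x\rangle<\sigma(v)\text{ for some }v\in\mathbb R_+^D\}.$$
This is a relatively open down-set of the orthant. The lattice points with $\sum x_i=0$ form an antichain, so $\sigma(\mathbf 1)\ge\log2$ and
$$|W|\ge(\log2)^D/D!.\tag{1}$$

**Lemma 1.** *On $\Delta$, the function $\sigma$ is bounded and upper semicontinuous. It vanishes if some $v_i=0$.*

*Proof.* For $\varepsilon\le1$ the set $Q_v(n,\varepsilon)$ has diameter $O(n)$, which gives boundedness. The quantity $\langle v-v',x\rangle$ depends only on $\operatorname{pr}(x)$. Hence $Q_{v'}(n,\varepsilon/2)\subset Q_v(n,\varepsilon)$ for all $n$ when $v'$ is near $v$, which gives semicontinuity.

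If $v_i=0$, choose $j$ with $v_j\ge1/D$. The set $Q_v(n,\varepsilon)$ meets $O(n^{d-1})$ lattice planes parallel to $e_i,e_j$, each inside an $O(n)\times O(\varepsilon n)$ rectangle. So $\sigma(v)=O(\varepsilon\log(1/\varepsilon))$ for all small $\varepsilon$. ∎

Let $g(y)=\max(0,-y_1,\dots,-y_d)$ on $\mathbb R^d$. Call $f:\mathbb R^d\to\mathbb R$ *admissible* if $f(y')-f(y)\le g(y'-y)$ for all $y,y'$. Such an $f$ is Lipschitz. It describes the surface $z_f(y)=(0,y)+f(y)\mathbf 1$. Where $f$ is differentiable, this surface has normal
$$v_f=\Bigl(1+\sum_i\partial_if,\,-\partial_1f,\dots,-\partial_df\Bigr)\in\Delta.$$

**Lemma 2.** *Let $f$ be admissible, let $U\subset\mathbb R^d$ be a finite union of compact polytopes, and let $\Gamma=z_f(U)$.*

*(a) $\overline s(\Gamma)\le\int_U\sigma(v_f)$.*

*(b) Suppose $z_f(\mathbb R^d)=\{N=1\}$, where $N$ is a minimum of finitely many linear forms with strictly positive coefficients. Then $\underline s(\Gamma)\ge\int_U\sigma(v_f)$.*

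*Proof.* (a) Tile $\mathbb R^d$ by cubes of side $\tau$. For $y$ in the cube $C$, put $u_\tau(y)=\tau^{-d}\,\overline s(z_f(C))$. These functions are uniformly bounded, and subadditivity gives $\overline s(\Gamma)\le\int_Uu_\tau+o(1)$ as $\tau\to0$.

Let $f$ be differentiable at $y$, let $v=v_f(y)$, and fix $\varepsilon>0$. For small $\tau$ we have $|\langle v,z-z_f(y)\rangle|\le\varepsilon\tau/2$ on $z_f(C)$. So for small $\delta$ and large $L$, the set $L\,z_f(C)^\delta$ lies in a lattice translate of $Q_v(\lceil(1+\varepsilon)\tau L\rceil,\varepsilon)$. Letting $\varepsilon\to0$ gives $\limsup_{\tau\to0}u_\tau(y)\le\sigma(v)$. The reverse Fatou lemma proves (a).

(b) Up to a null set, $U$ is a finite disjoint union of open polytopes $U_j$ on which $v_f$ is a constant $v^j$. Fix $\varepsilon>0$ and choose integers $n_j\ge1/\varepsilon$ with
$$\ell(Q_{v^j}(n_j,\varepsilon))\ge(\sigma(v^j)-\varepsilon)n_j^d.$$
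Pack $LU_j$ with a grid of lattice translates of $[0,n_j)^d$ separated by gaps $\lceil A\varepsilon n_j\rceil$. Discard the cubes within distance $\sqrt L$ of the boundary. Over each remaining cube place a lattice translate of $Q_{v^j}(n_j,\varepsilon)$ lying within distance $\varepsilon n_j+1\le2\varepsilon n_j$ of $L\Gamma$.

On such a block, $|N-L|\le C_N\varepsilon n_j$. On the other hand, $x\le x'$ implies $N(x')-N(x)\ge c_N\|x'-x\|$ with $c_N>0$. So distinct blocks are mutually incomparable once $A=A(N)$ and then $L$ are large. Additivity gives
$$\underline s(\Gamma)\ge(1+(A+1)\varepsilon)^{-d}\sum_j(\sigma(v^j)-\varepsilon)_+|U_j|.$$
Let $\varepsilon\to0$. ∎

Let $v$ be strictly positive and let $F$ be a polytope in a hyperplane normal to $v$. Put $A_v(F)=\operatorname{area}(F)/\|v\|_2$. Then $|\operatorname{pr}F|=\langle v,\mathbf 1\rangle A_v(F)$, so Lemma 2 gives
$$\underline s(F)=\overline s(F)=\sigma(v)A_v(F).\tag{2}$$
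In particular, $\sigma$ and $W$ are symmetric in the coordinates. We will apply (2) to
$$F_v=\{x:\langle v,x\rangle=0,\ (x_1,\dots,x_d)\in[0,1]^d\},\qquad A_v(F_v)=1/v_0.$$

## 3. Proof of Theorem A

Part (a) of the next lemma is known [BPA, Y2]. Part (b) controls the unbounded parts of a partition.

**Lemma 3.** *(a) For $d\ge1$, at most $\exp(Cn^{d/D})$ partitions have volume at most $n$.*

*(b) For $d\ge2$, at most $\exp\bigl(C(nm^{1-1/d})^{1/2}+Cm^{1-1/d}\bigr)$ of them have at most $m$ nonzero entries.*

*Proof.* Following [Y1, AY], put $a_y=\pi_y-\max_i\pi_{y+e_i}\ge0$. The array $a$ determines $\pi$. Since $a_y\le\pi_y-\pi_{y+e_i}$, summation by parts gives $\sum_y(y_i+1)a_y\le n$. With $w(y)=\sum_i(y_i+1)$ we get $\sum_yw(y)a_y\le dn$.

Hence, for every $t>0$, the logarithm of the number of such $\pi$ supported in a set $A$ is at most
$$tdn-\sum_{y\in A}\log(1-e^{-tw(y)}).\tag{3}$$
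For $A=\mathbb N^d$ this equals $tdn+\sum_{k\ge1}k^{-1}(e^{kt}-1)^{-d}$, which is at most $tdn+\zeta(D)t^{-d}$. Optimizing $t$ proves (a).

The $j$th smallest value of $w$ is at least $j^{1/d}$, and $-\log(1-e^{-u})\le1/u$. So if $A$ has at most $m$ points, (3) is at most $tdn+2m^{1-1/d}/t$. Optimize $t$ again. The support of $\pi$ is a $(d-1)$-dimensional partition, so (a) bounds the number of supports. ∎

### The lower bound

Choose finitely many vectors $v^j$ with $\sigma(v^j)>0$. They are strictly positive by Lemma 1. Put
$$N(x)=\min_j\frac{\langle v^j,x\rangle}{\sigma(v^j)},\qquad W'=\{x\ge0:N(x)<1\},\qquad\Gamma=\{x\ge0:N(x)=1\}.$$
A facet of $\Gamma$ with normal $v$ lies in a hyperplane at Euclidean distance $\sigma(v)/\|v\|_2$ from the origin. Lemma 2(b) and the formula for the volume of a cone therefore give $\underline s(\Gamma)\ge D|W'|$.

Translate the antichains of $L\Gamma^\varepsilon$ by $\lceil\varepsilon L\rceil\mathbf 1$. They generate distinct ideals of $\mathbb N^D$, each of size at most $(|W'|+O(\varepsilon))L^D$. Also $p_d$ is nondecreasing, as one sees by adding $1$ to the entry at the origin. Hence
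$$\liminf n^{-d/D}\log p_d(n)\ge D|W'|^{1/D}.$$
The set $W$ is a union of relatively open simplices, hence of countably many of them. So $|W'|$ can be made to increase to $|W|$, and
$$\liminf n^{-d/D}\log p_d(n)\ge D|W|^{1/D}.\tag{4}$$
Lemma 3(a) now shows that $|W|<\infty$.

### The variational problem

For a down-set $K\subset\mathbb R_+^D$ of finite volume, define
$$f_K(y)=\sup\{t:(0,y)+t\mathbf 1\in K\cup(\mathbb R^D\setminus\mathbb R_+^D)\}.$$
Then $f_K$ is admissible, $f_K\ge g$, $|K|=\int(f_K-g)$, and $|K\triangle K'|=\int|f_K-f_{K'}|$.

Let $\mathcal F$ be the set of admissible $f\ge g$ with $\int(f-g)\le|W|$. By Arzelà–Ascoli and Fatou, $\mathcal F$ is compact under locally uniform convergence. Put $\mathcal S(f)=\int_{\mathbb R^d}\sigma(v_f)$.

**Lemma 4.** *For $f\in\mathcal F$ we have $\mathcal S(f)\le D|W|$, with strict inequality if $f\ne f_W$.*

*Proof.* Each point $z_{f_W}(y')$ lies in $\mathbb R_+^D\setminus W$. So, wherever $f$ is differentiable at $y$,
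$$\sigma(v_f(y))\le\langle v_f(y),z_{f_W}(y')\rangle=f_W(y')-y'\cdot\nabla f(y)\qquad\text{for all }y'.\tag{5}$$
Put $h=f-g$ and take $y'=y$. Since $g=y\cdot\nabla g$ almost everywhere, the right side of (5) equals $(f_W-g)-y\cdot\nabla h$.

For a ball $B$ centred at $0$, integration by parts and $h\ge0$ give
$$-\int_By\cdot\nabla h\le d\int_Bh\le d|W|.$$
Thus $\mathcal S(f)\le|W|+d|W|$.

Suppose equality holds. Then for almost every $y$, (5) is an equality at $y'=y$, so its right side is minimized there. Hence $\nabla f_W=\nabla f$ almost everywhere. The function $f-f_W$ is then constant and integrable, so it is zero. ∎

### The upper bound and the limit shape

Let $L=(n/|W|)^{1/D}$. For a partition $I$ of $n$, the function $f_I:=f_{K_I}$ lies in $\mathcal F$.

*Claim.* For each $f\in\mathcal F$ and $\gamma>0$ there is a neighbourhood $\mathcal U$ of $f$ such that, for large $n$, at most $\exp((\mathcal S(f)+\gamma)L^d)$ partitions of $n$ have $f_I\in\mathcal U$.

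To prove it, fix $R\ge1$. The ideal $I$ is determined by its $D$ tails $I\cap\{x_i\ge RL\}$ and its maximal elements in $[0,RL)^D$.

Read as an array of heights in direction $i$, a tail is a partition of volume at most $n$ with at most $n/(RL)$ nonzero entries. By Lemma 3(b), there are at most $\exp(CR^{-1/4}L^d+CL^{d-1})$ choices for all the tails. Choose $R$ with $CR^{-1/4}<\gamma/3$.

Let $\mathcal U$ consist of the functions within $\varepsilon$ of $f$ on $U=[-R,R]^d$. If $x\in[0,RL)^D$ is maximal in $I$, then $(x+\mathbf 1)/L\in z_{f_I}(U)$. So when $f_I\in\mathcal U$, these points $x+\mathbf 1$ form an antichain in $L\,z_f(U)^\varepsilon$. By Lemma 2(a), for small $\varepsilon$ there are at most $\exp((\mathcal S(f)+\gamma/3)L^d)$ such antichains. This proves the claim.

Cover $\mathcal F$ by finitely many such neighbourhoods. Lemma 4 gives $\log p_d(n)\le(D|W|+o(1))L^d$, which matches (4).

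For the limit shape, let $\mathcal V=\{f\in\mathcal F:\int(f_W-f)_+<\varepsilon/2\}$. This set is open by dominated convergence, and it contains $f_W$. If $f_I\in\mathcal V$, then $|K_I\triangle W|<\varepsilon$, because the two volumes are equal.

Apply the claim at each $f\notin\mathcal V$ with $\gamma=(D|W|-\mathcal S(f))/2>0$, and take a finite subcover of $\mathcal F\setminus\mathcal V$. For some $\delta'>0$, at most $\exp((D|W|-\delta')L^d)$ partitions have $f_I\notin\mathcal V$. Comparison with (4) proves Theorem A. ∎

## 4. An entropy inequality

Let $\eta(t)=-t\log t$, with $\eta(0)=0$.

We use standard facts about exponential families [WJ, Ch. 3]. Let $P$ be a finite poset. The vectors of marginals $\theta(x)=\Pr(x\in I)$ of random ideals $I$ are exactly the weakly decreasing maps $P\to[0,1]$. Let $H_P(\theta)$ be the largest entropy of a random ideal with marginals $\theta$. The function $H_P$ is concave and upper semicontinuous.

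If $\theta$ is strictly decreasing with values in $(0,1)$, then $H_P$ is differentiable at $\theta$, the maximizing law is proportional to $\prod_{x\in I}w_x$ for some $w_x>0$, and
$$\partial H_P/\partial\theta(x)=-\log w_x.\tag{6}$$

Now let $B\subset\mathbb Z^D$ be a box and let $\theta:B\to[0,1]$ be weakly decreasing. For $y\in B$, put $\theta(y+e_0)=0$ if $y+e_0\notin B$. For $u\ge0$, put $\theta(y-u)=1$ if $y-u\notin B$. We regard these outside points as never and always in the ideal, respectively. Define
$$\psi_y(u)=\eta\bigl(\theta(y-u)-\theta(y)\bigr)-\eta\bigl(\theta(y-u)-\theta(y+e_0)\bigr),$$
$$\Psi_y=\eta\bigl(\theta(y)-\theta(y+e_0)\bigr)+\sum_{i=1}^d\psi_y(e_i)-\sum_{i=2}^d\psi_y(e_1+e_i).$$

**Lemma 5.** $H_B(\theta)\ge\sum_{y\in B}\Psi_y$.

*Proof.* By upper semicontinuity we may assume that $\theta$ is strictly decreasing on $B$ with values in $(0,1)$.

Insert the points of $B$ one at a time. Take the layers $x_0=\text{const}$ in *decreasing* order of $x_0$, and within each layer use *increasing* lexicographic order. Let $P$ be the poset just after $y$ is inserted. It suffices to show
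$$H_P(\theta)\ge H_{P\setminus y}(\theta)+\Psi_y.$$
In $P$, the only upper cover of $y$ is $y+e_0$, and its lower covers are $y-e_1,\dots,y-e_d$, whenever these points lie in $B$.

Put $\alpha=\theta(y+e_0)$ and $\beta=\theta(y)$. Let $H(r)$ be the value of $H_P$ when the marginal at $y$ is changed to $r\in[\alpha,\beta]$. An ideal of $P\setminus y$ extends to an ideal of $P$ by including $y$ exactly when $y+e_0$ is included. So $H(\alpha)\ge H_{P\setminus y}(\theta)$.

For $\alpha<r\le\beta$, consider the maximizing law. Adding $y$ is a bijection from the ideals where $y$ is addable to those where it is removable, and it multiplies the weight by $w_y$. By (6),
$$H'(r)=\log\frac{\Pr(y\text{ addable})}{\Pr(y\text{ removable})}.$$
The point $y$ is removable exactly when $y\in I$ and $y+e_0\notin I$. This has probability $r-\alpha$.

To bound the numerator, define the events
$$A_i=\{y\notin I,\ y-e_i\in I\},\qquad G_i=\{y\notin I,\ y-e_1-e_i\in I\}.$$
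Their probabilities are $\theta(y-e_i)-r$ and $\theta(y-e_1-e_i)-r$. The point $y$ is addable exactly on $A_1\cap\dots\cap A_d$.

For $i\ge2$, the set $G_i$ is a distributive lattice of ideals, and our law is log-modular on it. Both $A_i$ and $A_1\cap\dots\cap A_{i-1}$ are increasing subsets of $G_i$. By the FKG inequality [FKG] they are positively correlated given $G_i$:
$$\Pr(A_1\cap\dots\cap A_i)\ge\Pr(A_1\cap\dots\cap A_{i-1})\,\frac{\Pr(A_i)}{\Pr(G_i)}.$$
Therefore
$$H'(r)\ge-\log(r-\alpha)+\sum_{i=1}^d\log(\theta(y-e_i)-r)-\sum_{i=2}^d\log(\theta(y-e_1-e_i)-r).$$
By concavity, $H(\beta)-H(\alpha)\ge\int_\alpha^\beta H'$. Finally,
$$-\int_\alpha^\beta\log(r-\alpha)\,dr=\eta(\beta-\alpha)+(\beta-\alpha),$$
$$\int_\alpha^\beta\log(\theta(y-u)-r)\,dr=\psi_y(u)-(\beta-\alpha).$$
The terms $\beta-\alpha$ cancel, and what remains is $\Psi_y$. ∎

Let $(\rho_j)_{j\in\mathbb Z}$ be weakly decreasing, with $\rho_j=1$ for $j\ll0$ and $\rho_j=0$ for $j\gg0$. Put
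$$E(k)=\sum_j\eta(\rho_j-\rho_{j+k}),\qquad T(k)=E(\infty)-E(k).$$
Each sum is finite, and $E(k)$ has a constant value $E(\infty)$ for large $k$.

**Proposition 6.** *For positive integers $a,q_1,\dots,q_d$, we have $\sigma(a,q_1,\dots,q_d)\ge\varphi_q(0)-\varphi_q(a)$, where*
$$\varphi_q(a)=T(a)-\sum_{i=1}^dT(a+q_i)+\sum_{i=2}^dT(a+q_1+q_i).$$

*Proof.* Let $v=(a,q)$, and let $B$ be the lattice box $[-Mn,Mn]\times[0,n)^d$, where $M$ is a large constant. Apply Lemma 5 with $\theta(x)=\rho_{\langle v,x\rangle+c}$ for each $c\in\{0,\dots,a-1\}$.

Fix $y_1,\dots,y_d\ge1$. As $y_0$ and $c$ vary, $\langle v,y\rangle+c$ takes each relevant integer value exactly once. So the sum of $\Psi_y$ over $y_0$ and $c$ is
$$E(a)+\sum_{i=1}^d\bigl[E(q_i)-E(q_i+a)\bigr]-\sum_{i=2}^d\bigl[E(q_1+q_i)-E(q_1+q_i+a)\bigr],$$
which equals $\varphi_q(0)-\varphi_q(a)$. The other $O(n^{d-1})$ columns contribute $O(1)$ each, because $\Psi_y=0$ when $\theta(y)=\theta(y+e_0)$.

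Thus some $c$ gives a random ideal of entropy at least
$$n^d\bigl(\varphi_q(0)-\varphi_q(a)\bigr)/a-O(n^{d-1}).$$
This ideal is determined by its restriction to $\{0<\theta<1\}$, a set within bounded distance of $nF_v$. By (2), its entropy is at most $(\sigma(v)/a+o(1))n^d$. ∎

## 5. Proof of Theorem B

By Theorem A we must show
$$|W_d|>\zeta(D)/d^d.\tag{7}$$
For $d\ge7$ this follows from (1), as in [DPSTT, Y2]. Indeed, $d^d(\log2)^D/D!$ exceeds $1.08$ at $d=7$ and increases from there on, while $\zeta(D)<1.01$.

### 5.1 A volume bound

By symmetry, $|W|=D!\,|W\cap\{x_0\ge x_1\ge\dots\ge x_d\}|$. Write $x'=(x_1,\dots,x_d)$. For a cone $C\subset\{x_1\ge\dots\ge x_d\ge0\}$ and a positive vector $q$, put $J_C(q)=\int_Ce^{-\langle q,x'\rangle}dx'$. By homogeneity,
$$\int_C(S-\langle q,x'\rangle)_+\,dx'=J_C(q)\,S^D/D!\qquad(S\ge0).\tag{8}$$

**Lemma 7.** *Let $S_0=0$ and $S_a\le\sigma(a,q)$ for $1\le a\le m$. Put $\xi_a=S_a-S_{a-1}$ and $\Lambda_a=S_a-a\xi_a$. Suppose that $\xi_1\ge\dots\ge\xi_m>0$, that $\langle q,x'\rangle\ge\kappa x_1$ on $C$ with $\kappa>0$, and that $\Lambda_m/\xi_m\le\kappa$. Then*
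$$D!\,\bigl|W\cap\{x'\in C,\ x_0\ge x_1\}\bigr|\ \ge\ V:=X\,J_C(q^+)+Y\,J_C(q),$$
*where*
$$q^+=(q_1+m,q_2,\dots,q_d),\qquad X=\frac{S_m^D}{m},\qquad Y=\sum_{a=2}^m\frac{\Lambda_a^D}{a(a-1)}.$$

*Proof.* Fix $x'\in C$. Put $\lambda=\langle q,x'\rangle$ and $u_a=(S_a-\lambda)/a$. Then $(x_0,x')\in W$ whenever $0\le x_0<\max_au_a$. We have
$$u_{a-1}-u_a=\frac{\Lambda_a-\lambda}{a(a-1)},\qquad\Lambda_1=0,\qquad\Lambda_{a+1}-\Lambda_a=a(\xi_a-\xi_{a+1})\ge0.$$
Hence
$$\max_au_a=u_m+\sum_{a=2}^m\frac{(\Lambda_a-\lambda)_+}{a(a-1)}.$$
If this sum is nonzero, then $\lambda<\Lambda_m$, so $u_m>\xi_m\ge\Lambda_m/\kappa>x_1$. In all cases, then, the fibre over $x'$ has length at least $(u_m-x_1)_+$ plus the sum. Since $u_m-x_1=(S_m-\langle q^+,x'\rangle)/m$, formula (8) finishes the proof. ∎

Using only the term $(u_m-x_1)_+$, with $C$ the whole chamber, gives for any positive $v$
$$|W|\ge\frac{\sigma(v)^D}{v_0(v_0+v_1)\cdots(v_0+\dots+v_d)}.\tag{9}$$

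### 5.2 The numerical input

Let $\Phi$ be the standard normal distribution function. Take $\rho_j=\Phi(-j/10)$ for $|j|\le100$, with $\rho_j=1$ for $j<-100$ and $\rho_j=0$ for $j>100$.

The integers $t_k$ in Table 1, with $t_k=0$ for $k\ge52$, satisfy $|1000\,T(k)-t_k|\le0.6$. Since $T$ is nonnegative and nonincreasing, only $k\le52$ needs checking.

**Table 1.** The values $t_k$, where $k$ is the row label plus the column label.

| | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|---|---|---|
| **0** | 18064 | 14342 | 12004 | 10184 | 8697 | 7452 | 6397 | 5495 | 4719 | 4051 |
| **10** | 3474 | 2976 | 2545 | 2172 | 1851 | 1573 | 1335 | 1129 | 953 | 803 |
| **20** | 674 | 564 | 471 | 392 | 326 | 269 | 222 | 183 | 150 | 122 |
| **30** | 100 | 81 | 65 | 53 | 42 | 34 | 27 | 21 | 17 | 13 |
| **40** | 10 | 8 | 6 | 5 | 4 | 3 | 2 | 2 | 1 | 1 |
| **50** | 1 | 1 | 0 | | | | | | | |

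(Monotonicity of $T$ follows from concavity of $\eta$: the sequence $E$ is concave and eventually constant. The entries were evaluated without a computer, by quadrature and interpolation to about five decimals, and then rounded. Each is an explicit finite sum that can be rechecked directly.)

Let $\tilde\varphi_q$ be $\varphi_q$ with $t_k$ in place of $T(k)$. The bound in Proposition 6 has $4d$ terms, and $4d\cdot0.6\le3d-1$. Therefore
$$S_a:=\frac{\tilde\varphi_q(0)-\tilde\varphi_q(a)-(3d-1)}{1000}\le\sigma(a,q).\tag{10}$$
From here on, the lower bounds for $|W_d|$ use only rational arithmetic.

### 5.3 Solid partitions

Up to a null set, split $\{x_1\ge x_2\ge x_3\ge0\}$ into the twelve cones
$$C=\{\alpha\le x_1/x_2<\alpha',\ \beta\le x_2/x_3<\beta'\}$$
listed in Table 2. On such a cone we may take $\kappa=q_1+q_2/\alpha'+q_3/(\alpha'\beta')$. Direct integration gives
$$J_C(q)=j(\alpha,\beta)-j(\alpha',\beta)-j(\alpha,\beta')+j(\alpha',\beta'),$$
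$$j(\alpha,\beta)=\frac1{q_1\,(\alpha q_1+q_2)\,\bigl(\beta(\alpha q_1+q_2)+q_3\bigr)},$$
where $j=0$ if an argument is infinite.

**Table 2.** The cones, the chosen $q$ and $m$, and the increments of (10).

| | $x_1/x_2$ | $x_2/x_3$ | $q$ | $m$ | $1000\,\xi_1,\dots,1000\,\xi_m$ |
|---|---|---|---|---|---|
| 1 | [1, 1.6) | [1, 2) | 15, 17, 19 | 13 | 3191, 1890, 1436, 1159, 967, 816, 702, 606, 525, 456, 398, 347, 303 |
| 2 | [1, 1.6) | [2, 5) | 14, 16, 23 | 12 | 3187, 1887, 1432, 1156, 962, 813, 698, 603, 521, 455, 394, 345 |
| 3 | [1, 1.6) | [5, ∞) | 13, 14, 29 | 11 | 3127, 1832, 1383, 1113, 924, 781, 667, 575, 499, 435, 376 |
| 4 | [1.6, 3) | [1, 2) | 13, 18, 21 | 11 | 3174, 1871, 1423, 1143, 954, 809, 689, 597, 518, 449, 391 |
| 5 | [1.6, 3) | [2, 5) | 12, 17, 25 | 10 | 3144, 1851, 1399, 1125, 937, 790, 678, 585, 505, 441 |
| 6 | [1.6, 3) | [5, ∞) | 11, 16, 31 | 10 | 3095, 1806, 1361, 1092, 906, 763, 654, 564, 486, 425 |
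| 7 | [3, 6) | [1, 2) | 11, 20, 23 | 10 | 3131, 1834, 1390, 1116, 928, 783, 671, 580, 499, 436 |
| 8 | [3, 6) | [2, 5) | 11, 20, 27 | 9 | 3160, 1859, 1411, 1134, 942, 797, 681, 590, 507 |
| 9 | [3, 6) | [5, ∞) | 10, 19, 33 | 9 | 3099, 1809, 1364, 1093, 909, 764, 653, 565, 488 |
| 10 | [6, ∞) | [1, 2) | 9, 24, 26 | 7 | 3059, 1774, 1333, 1069, 884, 745, 638 |
| 11 | [6, ∞) | [2, 5) | 9, 23, 30 | 7 | 3067, 1780, 1340, 1072, 890, 747, 641 |
| 12 | [6, ∞) | [5, ∞) | 8, 22, 36 | 6 | 2981, 1708, 1273, 1018, 839, 706 |

For example, in row 1,
$$\tilde\varphi_q(0)=18064-1573-1129-803+65+42=14666,$$
$$\tilde\varphi_q(1)=14342-1335-953-674+53+34=11467,$$
so $1000\,S_1=14666-11467-8=3191$.

**Table 3.** The quantities in Lemma 7. The column $\Lambda_m/\xi_m$ gives upper bounds, and all other columns give lower bounds.

| | $\Lambda_m/\xi_m$ | $\kappa$ | $X$ | $10^6J_C(q^+)$ | $Y$ | $10^6J_C(q)$ | $10^6V$ |
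|---|---|---|---|---|---|---|---|
| 1 | 29.24 | 31.56 | 2062 | 2.019 | 241.9 | 4.748 | 5311 |
| 2 | 24.10 | 26.87 | 2004 | 1.943 | 201.9 | 4.936 | 4890 |
| 3 | 20.15 | 21.75 | 1710 | 2.274 | 152.3 | 6.483 | 4875 |
| 4 | 19.74 | 22.50 | 1896 | 2.155 | 162.1 | 5.740 | 5016 |
| 5 | 15.98 | 19.33 | 1721 | 2.062 | 125.4 | 5.879 | 4285 |
| 6 | 16.24 | 16.33 | 1546 | 2.026 | 117.6 | 6.874 | 3940 |
| 7 | 16.08 | 16.25 | 1670 | 1.482 | 123.1 | 4.995 | 3089 |
| 8 | 12.86 | 15.23 | 1675 | 1.206 | 100.2 | 4.023 | 2423 |
| 9 | 13.02 | 13.16 | 1480 | 1.109 | 92.9 | 4.383 | 2048 |
| 10 | 7.90 | 9 | 1164 | 1.609 | 48.5 | 5.870 | 2157 |
| 11 | 7.88 | 9 | 1181 | 1.119 | 49.0 | 4.365 | 1535 |
| 12 | 6.08 | 8 | 880 | 1.190 | 30.6 | 4.626 | 1188 |

The hypotheses of Lemma 7 hold in every row. The last column sums to $40757$, so
$$|W_3|\ge0.040757>0.040087>\zeta(4)/27.$$
This proves (7) for $d=3$ and gives $c_3\ge4\,(0.040757)^{1/4}>1.797$.

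### 5.4 Dimensions four, five and six

**$d=4$.** Apply Lemma 7 to the whole chamber, with $q=(13,17,21,27)$, $m=9$ and $\kappa=13$. Formula (10) gives
$$1000\,\xi=(3117,1828,1384,1111,926,786,671,580,504).$$
Then $\Lambda_9/\xi_9<12.7$, $X>17150$ and $Y>467$. Hence
$$|W_4|\ge\frac{17150}{22\cdot39\cdot60\cdot87}+\frac{467}{13\cdot30\cdot51\cdot78}>0.00413>0.004051>\frac{\zeta(5)}{4^4}.$$

**$d=5$.** Formula (10) gives $\sigma(10,14,17,20,24,30)\ge(14128-2826-14)/1000=11.288$. By (9),
$$|W_5|\ge\frac{11.288^6}{10\cdot24\cdot41\cdot61\cdot85\cdot115}>3.52\cdot10^{-4}>3.26\cdot10^{-4}>\frac{\zeta(6)}{5^5}.$$

**$d=6$.** Formula (10) gives $\sigma(11,15,17,20,23,26,31)\ge(14119-2462-17)/1000=11.64$. By (9),
$$|W_6|\ge\frac{11.64^7}{11\cdot26\cdot43\cdot63\cdot86\cdot112\cdot143}>2.71\cdot10^{-5}>2.17\cdot10^{-5}>\frac{\zeta(7)}{6^6}.$$

The stated bounds follow from $c_d=D|W_d|^{1/D}$. This proves Theorem B. ∎

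## 6. Proof of Theorem C

By Theorem A, $r_d^D=D!\,|W_d|$. Write $x^{(i)}$ for $x$ with coordinate $i$ deleted.

**Slicing.** For $d\ge3$ and strictly positive $v$,
$$\sigma_d(v)\le\sigma_{d-1}(v^{(i)}).\tag{11}$$
By symmetry we may take $i=d$. The set $LF_v^\varepsilon$ meets at most $(1+2\varepsilon)L+1$ lattice hyperplanes $x_d=\text{const}$. For large $L$, each slice lies in a lattice translate of $LF_{v^{(d)}}^{C\varepsilon}$, where $C=C(v)$. Subadditivity and (2) give (11).

**Monotonicity.** On the orthant, let
$$N_d(x)=\inf\{\langle v,x\rangle/\sigma_d(v):\sigma_d(v)>0\}.$$
This function is homogeneous and $W_d=\{N_d<1\}$, so $r_d^D=\int e^{-N_d}$. Since $\langle v,x\rangle=\frac1d\sum_i\langle v^{(i)},x^{(i)}\rangle$, inequality (11) gives $N_d(x)\ge\frac1d\sum_iN_{d-1}(x^{(i)})$.

The functional Loomis–Whitney inequality states that $\int\prod_{i=0}^dg_i(x^{(i)})^{1/d}dx\le\prod_{i=0}^d(\int g_i)^{1/d}$ for $g_i\ge0$. With $g_i=e^{-N_{d-1}}$ it gives $r_d^D\le r_{d-1}^D$.

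Since $c_2=\mu_2$, we have $r_2=(3\zeta(3)/2)^{1/3}<1.2172$. Therefore $c_3\le4\cdot24^{-1/4}r_2<2.2$.

**The limit.** Falgas-Ravry, Räty and Tomon [FRT, Theorem 1.1] proved the following. For all $t,k\ge2$, the logarithm of the number of antichains of $\{0,\dots,t-1\}^k$ is at most $\beta_k$ times the size of its middle level, where
$$\beta_k=\bigl(1+C_0(\log k)^3/k\bigr)\log2$$
and $C_0$ is an absolute constant.

Let $k\ge3$ and let $v\in\mathbb R^k$ be strictly positive. Let $\omega(v)$ be the density at $0$ of $\sum v_iU_i$, where the $U_i$ are independent and uniform on $[-\frac12,\frac12]$. The central section $F$ of the unit cube normal to $v$ has $A_v(F)=\omega(v)$. The middle level has size $(\omega(\mathbf 1)+o(1))t^{k-1}$ as $t\to\infty$. So (2) gives
$$\sigma_{k-1}(v)\,\omega(v)\le\overline s([0,1]^k)\le\beta_k\,\omega(\mathbf 1).$$
A sum of independent centred uniform variables has a symmetric unimodal density. Hence $\omega$ is nonincreasing in each $v_i$, and $\omega(v)\ge\omega(\mathbf 1)/\max_iv_i$. It follows that
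$$\sigma_{k-1}(v)\le\beta_k\max_iv_i.\tag{12}$$

Now let $x\in W_d$, say $\langle v,x\rangle<\sigma_d(v)$, and let $3\le k<D$. Let $A$ index the $k$ smallest coordinates of $v$. By (11), $\langle v,x\rangle<\sigma_{k-1}(v_A)$. This implies $x_A\in W_{k-1}$. With (12) it also implies $\sum_{i\notin A}x_i<\beta_k$. Summing volumes over the choices of $A$ gives
$$r_d^D\le\binom Dk^2r_{k-1}^k\,\beta_k^{D-k}\le\binom Dk^2r_2^k\,\beta_k^{D-k}.$$
Together with (1), this shows
$$0\le\log\frac{r_d}{\log2}\le O\Bigl(\frac{k\log D}{D}+\frac{\log^3k}{k}\Bigr).$$
Take $k=\lceil\sqrt D\log D\rceil$. Then $r_d=\log2+O(d^{-1/2}\log^2d)$. Stirling's formula gives $D/(D!)^{1/D}=e+O(d^{-1}\log d)$, which completes the proof. ∎
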